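\documentclass[twoside,reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb,a4}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\av}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}

\title[Magnetic Schr\"odinger operator with critical potentials]
{Uniqueness in an inverse boundary problem for a magnetic Schr\"odinger
operator with large potentials of critical regularity}
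\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on any bounded open set in $\R^n$, $n\ge3$, the Cauchy data of a
magnetic Schr\"odinger operator determine the magnetic field and the electric
potential, when the magnetic potential is in $L^n$ and the electric potential
is in $L^{n/2}+\dv L^n$. These spaces are scale invariant, the potentials may
be complex, and no smallness is assumed. The result extends to a class of form
bounded potentials. The proof combines a convexified Carleman estimate with
bounds for singular values.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

Let $\Omega$ be a bounded open subset of $\R^n$, $n\ge 3$, and put
$D=-i\nabla$. This paper concerns the operator
\[
L_{A,q}=(D+A)^2+q,\qquad q=V+\dv F,
\]
where $A,F:\Omega\to\C^n$ and $V:\Omega\to\C$ are always extended by zero to
$\R^n$. It is defined through the bilinear form
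\[
\cB^\Omega_{A,q}(u,v)=\int_\Omega\big((D+A)u\cdot(-D+A)v+Vuv
-F\cdot\nabla(uv)\big)\,dx .
\]
We write $\cB_{A,q}$ for the same integral over $\R^n$. If $A,F\in L^n$ and
$V\in L^{n/2}$, these forms are bounded on $H^1(\R^n)$. None of these Lebesgue
exponents can be lowered, and they are the ones left invariant by scaling.

Let $\mathcal H$ be the space of restrictions to $\Omega$ of functions in
$H^1(\R^n)$. If $u\in\mathcal H$ and $L_{A,q}u=0$ in $\Omega$, then
$\cB^\Omega_{A,q}(u,\cdot)$ is a functional on the trace space
$\mathcal H/H^1_0(\Omega)$. With $[u]$ denoting the class of $u$ in this space,
the set of the Cauchy data is
\[
C_{A,q}=\big\{([u],\cB^\Omega_{A,q}(u,\cdot)):u\in\mathcal H,\
L_{A,q}u=0\text{ in }\Omega\big\}.
\]
For Lipschitz $\Omega$ we have $\mathcal H=H^1(\Omega)$, and this is the usual
definition. In general, equality of the Cauchy data defined with
$H^1(\Omega)$, as in \cite{KU}, implies equality of ours. Because of gauge
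invariance, the inverse problem is to recover the magnetic field $dA$ and the
potential $q$ from $C_{A,q}$.

For $A=0$, uniqueness goes back to Sylvester and Uhlmann \cite{SU}. It was
extended to unbounded $q$ in \cite{Cha}, and to $q\in L^{n/2}$ by Lavine and
Nachman, see \cite{DKS}. The magnetic problem was solved by Sun \cite{Sun}
under a smallness condition, and in \cite{NSU} for smooth potentials of any
size. After the improvements in \cite{Tol,Pan,Salo}, Krupchyk and Uhlmann
\cite{KU} reached $A,q\in L^\infty$ for all $n\ge3$. The only result for
unbounded $A$ known to us is that of Haberman \cite{Hab18}. There $n=3$, the
potentials are compactly supported in a ball, $q\in W^{-1,3}$, and $A$ is small
in $W^{s,3}$ for some $s>0$. Haberman raises the question of removing the
smallness and the extra differentiability. We remove both, in every dimension.

\begin{thm}\label{thm_crit}
Let $\Omega\subset\R^n$, $n\ge3$, be bounded and open. For $j=1,2$, let
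$A_j,F_j\in L^n(\Omega,\C^n)$, $V_j\in L^{n/2}(\Omega,\C)$, and
$q_j=V_j+\dv F_j$. If $C_{A_1,q_1}=C_{A_2,q_2}$, then $dA_1=dA_2$ and
$q_1=q_2$ as distributions on $\R^n$.
\end{thm}

Every $q\in W^{-1,n}$ with compact support in $\Omega$ has this form, so the
theorem contains the main results of both \cite{KU} and \cite{Hab18}.

The proof needs much less integrability. For a measurable function $g$, let
$\beta(g)\in[0,\infty]$ be the infimum of the numbers $\beta\ge0$ for which
\[
\|gu\|_{L^2}^2\le\beta\|\nabla u\|^2_{L^2}+C_\beta\|u\|^2_{L^2},
\qquad u\in H^1(\R^n).
\]
Put $w=|A|+|F|+|V|^{1/2}$. We call $(A,q)$ \emph{admissible} if $w\in L^p$ for
some $p>2$, and
\[
\beta(w)<\infty,\qquad \beta(|\Im A|+|F|)=0,\qquad
\beta\big((\Re V)_-^{1/2}\big)<1 .
\]
The displayed conditions make $\cB_{A,q}$ bounded on $H^1$ and give G\aa
rding's inequality. The Cauchy data are defined as before.

\begin{thm}\label{thm_main}
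Theorem \ref{thm_crit} remains true for all admissible $(A_1,q_1)$ and
$(A_2,q_2)$.
\end{thm}

Since $n>2$ and $\beta(g)=0$ for $g\in L^n$, this implies Theorem
\ref{thm_crit}. It also allows real $A\in L^{n,\infty}$ of any size, together
with $q=c|x|^{-2}$ on $\Omega$ for any $c>-(n-2)^2/4$. Singularities
$w=O(|x_1|^{-a})$, $a<1/2$, along a hyperplane are allowed as well.

The closest work in terms of method concerns Calder\'on's problem, where $A=0$.
Averaging over the complex frequency was introduced there by Haberman and
Tataru \cite{HT}. Caro and Rogers \cite{CR} treated Lipschitz conductivities
using a weight with a large convexity parameter, and Haberman \cite{Hab15}
treated $W^{1,n}$ conductivities for $n=3,4$. Recently Chen, Jiang, Liu and Tao
\cite{CJLT1} obtained $W^{1,n}$ in the remaining dimensions, and then
\cite{CJLT2} several rougher classes, including uniformly elliptic $W^{1,2}$
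conductivities. They superpose harmonic exponentials of frequency $\tau$,
impose $o(\tau^{n-2})$ linear conditions to make the equation for the remainder
solvable, and conclude by estimating a trace norm. Our proof has this general
scheme, for which we refer to \cite{CJLT1}, although it quotes no result from
those papers.

A magnetic potential creates three further difficulties. First, it enters the
conjugated operator as $\tau A$, so a direct Schatten bound leaves
$O(\tau^{n-2})$ conditions, as many as there are independent exponentials. In
Proposition \ref{prop_solv} we show that convexifying the weight, which in
\cite{KU} absorbs a bounded $A$, reduces this number to an arbitrarily small
fraction. Secondly, the solutions have rough amplitudes depending on the
direction, and are not close to harmonic functions. This is handled in
Proposition \ref{prop_trace}. Thirdly, the remainders produced by $A$ are so
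large that a direct estimate of their pairing with $\dv F$ diverges
logarithmically. Proposition \ref{prop_av} removes the divergence.

Section \ref{sec_CGO} constructs the solutions and derives a uniqueness
criterion from them. Section \ref{sec_av} proves the averaged estimate needed
for $\dv F$, and Section \ref{sec_proof} proves Theorem \ref{thm_main}.

\section{Construction of complex geometric optics solutions}\label{sec_CGO}

Fix balls $B_0\Subset B\Subset B_1\Subset B_2$ centered at the origin, with
$\overline\Omega\subset B_0$. Fix also $\chi\in C_0^\infty(B)$ equal to $1$
near $\overline{B_0}$, and $\chi_1\in C_0^\infty(B_1)$ equal to $1$ near
$\overline B$, both with values in $[0,1]$. We write $\|\cdot\|_p$ for the norm
of $L^p(\R^n)$, and $\|\cdot\|$ for the $L^2$ norm or an operator norm.
Pairings are bilinear, and $\hat g(\xi)=\int e^{-ix\cdot\xi}g\,dx$.

Let $e\in S^{n-1}$, $\tau\ge1$, and $x_1=x\cdot e$. The operator
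$P_\tau=e^{-\tau x_1}(-\Delta)e^{\tau x_1}$ has symbol
$P_\tau(\xi)=|\xi|^2-\tau^2-2i\tau e\cdot\xi$. It vanishes on $\tau S_e$, where
$S_e=S^{n-1}\cap e^\perp$. Let $d_\tau(\xi)$ be the distance from $\xi$ to
$\tau S_e$, and let $\Lambda$ be the multiplier with symbol
$(\tau^2+|\xi|^2)^{1/2}$. Writing $\xi=\xi_1e+\xi'$ with $\xi'\perp e$, we have
$|P_\tau(\xi)|^2=d_\tau(\xi)^2(\xi_1^2+(\tau+|\xi'|)^2)$. Thus the symbols
satisfy
\begin{equation}\label{eq_symbol}
d_\tau\Lambda\le|P_\tau|\le\sqrt2\,d_\tau\Lambda,\qquad
d_\tau\le2\Lambda,\qquad \Lambda\le2\tau+d_\tau .
\end{equation}
Let $X$ and $Y$ be $H^1(\R^n)$ and $H^{-1}(\R^n)$ with the norms
\[
\|u\|_X=\|(1+d_\tau(D))u\|,\qquad \|f\|_Y=\|\Lambda^{-1}f\| .
\]
As $d_\tau$ and $\Lambda$ are $1$--Lipschitz in $\xi$, multiplication by a
$C_0^\infty$ function is bounded on $X$ and on $Y$, uniformly in $(e,\tau)$.

Throughout, $N=\lceil\tau^{n-2}\rceil$ and $0<\eps<1$. For a bounded operator
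$T$ between Hilbert spaces and real $k\ge0$, put
\[
s_k(T)=\inf\{\|T-T'\|:\operatorname{rank}T'\le k\},\qquad
|T|_\rho=\Big(\frac1N\sum_{j=0}^\infty s_j(T)^\rho\Big)^{1/\rho}.
\]
Thus $|T|_\rho$ is a normalized Schatten norm, and
$s_{\eps N}(T)\le\eps^{-1/\rho}|T|_\rho$. If $\|Tu\|\le\|T'u\|$ for all $u$,
then $s_k(T)\le s_k(T')$. A bilinear form is regarded as an operator from the
first space to the dual of the second. We shall use the Kato--Seiler--Simon
inequality \cite[Theorem 4.1]{Simon} for operators on $L^2(\R^n)$,
\begin{equation}\label{eq_KSS}
|g(x)\sigma(D)|_\rho\le N^{-1/\rho}\|g\|_\rho\|\sigma\|_\rho,
\qquad 2\le\rho<\infty .
\end{equation}

We begin with G\aa rding's inequality.

\begin{lem}\label{lem_garding}
Let $(A,q)$ be admissible and let $g\ge0$, $\beta(g)=0$. There are $c,C>0$ such
that for all $\tau\ge1$ and all real vector fields $G$ with $|G|\le g+2\tau$,
\[
\Re\cB_{A+iG,q}(u,\overline u)\ge c\|\nabla u\|^2-C\tau^2\|u\|^2,
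\qquad u\in H^1(\R^n).
\]
\end{lem}

\begin{proof}
With $U=(D+\Re A)u$, the left hand side equals
\[
\|U\|^2-\|(\Im A+G)u\|^2+\int\big(\Re V|u|^2-\Re F\cdot\nabla|u|^2\big)dx .
\]
The diamagnetic inequality $|\nabla|u||\le|U|$ allows us to replace $\nabla u$
by $U$ in the inequalities defining $\beta$. Hence
$\|\nabla u\|\le\|U\|+\|wu\|\le C(\|U\|+\|u\|)$, and the term with $V$ is at
least $-\beta\|U\|^2-C\|u\|^2$ for some $\beta<1$. The terms with $\Im A+G$ and
$F$ are bounded by $\delta\|U\|^2+C_\delta\tau^2\|u\|^2$ for every $\delta>0$.
\end{proof}

For a real weight $\varphi$ with $|\nabla\varphi|\le2\tau$ on $B_2$, write
$L_\varphi=e^{-\varphi}L_{A,q}e^\varphi=P_\varphi+\cA_\varphi$, where
$P_\varphi=(D-i\nabla\varphi)^2$ and
\[
\cA_\varphi=A\cdot(D-i\nabla\varphi)+(D-i\nabla\varphi)\cdot A+A^2+q .
\]
For $\varphi=\tau x_1$ we write $L_\tau$ and $\cA_\tau$. Since
\[
|\langle\cA_\varphi u,v\rangle|\le
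C\int\big(w|\nabla u||v|+w|u|(\tau|v|+|\nabla v|+w|v|)\big)dx ,
\]
the operator $\cA_\varphi$, as well as each of its terms, satisfies
\begin{equation}\label{eq_pert}
\|\cA_\varphi u\|_Y\le C\|\Lambda u\|,\qquad
\|\cA_\varphi u\|_Y\le C\big(\|wu\|+\tau^{-1}\|w\nabla u\|\big).
\end{equation}
Here $C$ depends only on $n$ and the norm of $w:H^1\to L^2$.

\begin{prop}\label{prop_solv}
Let $(A,q)$ be admissible. For every $\eps$ there is $C_\eps$ with the
following property. For all sufficiently large $\tau$, there are a closed
subspace $Y_0\subset Y$ of codimension at most $\eps N$ and a linear map
$\mathcal G:Y_0\to X$ such that $\|\mathcal G\|\le C_\eps$ and
$L_\tau\mathcal Gf=f$ in $B$ for all $f\in Y_0$.
\end{prop}

\begin{proof}
Let $\varphi=\tau x_1+\kappa^2x_1^2/2$, with $\kappa\ge1$ to be chosen. We take
$\tau\gg\kappa^2$, so that $\tau/2\le\varphi'\le2\tau$ on $B_2$, where
$\varphi'=\tau+\kappa^2x_1$. The constants $C$ below do not depend on $\kappa$
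or $\tau$.

Let $f\in Y$. By Lemma \ref{lem_garding} and the Lax--Milgram theorem, for a
fixed large $C_0$ there is a unique $z\in H^1_0(B_2)$ with
$(L_\varphi+C_0\tau^2)z=f$ in $B_2$, and $\|\Lambda z\|\le C\|f\|_Y$. Put
$g=C_0\tau^2z$, so that $\|g\|\le C\tau\|f\|_Y$.

Next we solve $P_\varphi y=g$. We have $P_\varphi^*=\mathsf S+i\mathsf T$ with
$\mathsf S=D^2-\varphi'^2$ and $\mathsf T=\varphi'D_1+D_1\varphi'$, and
$i[\mathsf S,\mathsf T]=4\kappa^2(D_1^2+\varphi'^2)$. This gives the standard
Carleman estimate $\|P_\varphi^*v\|\ge\kappa\tau\|v\|$ for
$v\in C_0^\infty(B_2)$. By duality there is a solution $y\in L^2(B_2)$, linear
in $g$, of norm at most $\|g\|/(\kappa\tau)$. It lies in
$H^2_{\rm loc}(B_2)$, and Caccioppoli's inequality bounds
$\|\nabla y\|_{L^2(B_1)}$ by $C(\tau\|y\|_{L^2(B_2)}+\tau^{-1}\|g\|)$. Therefore
\begin{equation}\label{eq_y}
\kappa\tau\|y\|_{L^2(B_1)}+\kappa\|\nabla y\|_{L^2(B_1)}\le C\tau\|f\|_Y ,
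\end{equation}
and
\begin{equation}\label{eq_parametrix}
L_\varphi(z+\chi_1y)=f+\cA_\varphi(\chi_1y)\quad\text{in }B .
\end{equation}

We now freeze $\varphi'$ on slabs of width $1/\kappa$. Choose
$\vartheta\in C_0^\infty((-1,1))$ whose integer translates sum to $1$, and set
\[
y_j=\vartheta(\kappa x_1-j)\chi_1y,\quad \tau_j=\tau+\kappa j,\quad
\Omega_j=B_1\cap\{|\kappa x_1-j|<2\}.
\]
Only $|j|\le C\kappa$ occur, so $\tau/2\le\tau_j\le2\tau$. On the support of
$y_j$ we have $|\varphi'-\tau_j|\le\kappa$. Hence, pointwise,
\[
|P_{\tau_j}y_j|+\kappa|\nabla y_j|+\kappa\tau|y_j|
\le C\one_{\Omega_j}\big(|g|+\kappa|\nabla y|+\kappa\tau|y|\big).
\]
The slabs have bounded overlap, so \eqref{eq_symbol} and \eqref{eq_y} give
\begin{equation}\label{eq_hj}
\sum_j\|h_j\|^2\le C\|f\|_Y^2,\qquad
h_j:=\tau^{-1}\Lambda\,(\kappa+d_{\tau_j}(D))y_j .
\end{equation}
As $d_\tau\le d_{\tau_j}+C\kappa^2$, it follows that
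$\|z+\chi_1y\|_X\le C_\kappa\|f\|_Y$.

Take $\tilde\vartheta\in C_0^\infty((-2,2))$ equal to $1$ on $[-1,1]$, and
$R\ge4$. Write $\chi_1y=y'+y''$, where
\[
y'=\sum_j\tilde\vartheta(\kappa x_1-j)\one_{|D|>R\tau}\,y_j,\qquad
y''=\sum_j\tilde\vartheta(\kappa x_1-j)\one_{|D|\le R\tau}\,y_j .
\]
For $|\xi|>R\tau$ we have $d_{\tau_j}(\xi)\ge R\tau/2$. Thus
$\|\Lambda y'\|\le CR^{-1}\|f\|_Y$ by \eqref{eq_hj}. Using \eqref{eq_pert}, we
fix $R$, independent of $\kappa$ and $\tau$, so that
$\|\cA_\varphi y'\|_Y\le\|f\|_Y/4$. The second bound in \eqref{eq_pert} gives
\[
\|\cA_\varphi y''\|_Y^2\le C\sum_j\|w\one_{\Omega_j}\sigma_j(D)h_j\|^2,\qquad
\sigma_j(\xi)=\frac{(\tau,\xi)}{|(\tau,\xi)|}\,
\frac{\one_{|\xi|\le R\tau}}{\kappa+d_{\tau_j}(\xi)} .
\]
Polar coordinates in $\xi'$ show that
\[
\|\sigma_j\|_p^p\le CN\int_{\R^2}(\kappa+|s|)^{-p}ds\le CN\kappa^{2-p}.
\]
By \eqref{eq_KSS} and \eqref{eq_hj}, the operator
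$T:f\mapsto\cA_\varphi y''$ on $Y$ satisfies
\[
|T|_p^p\le C\kappa^{2-p}\sum_j\|w\|^p_{L^p(\Omega_j)}\le C\kappa^{2-p}.
\]
Since $p>2$, we can fix $\kappa=\kappa(\eps)$ so that $s_{\eps N}(T)<1/4$.

The right hand side of \eqref{eq_parametrix} is now $(1+T_0+T_1)f$, with
$\|T_0\|\le1/2$ and $\operatorname{rank}T_1\le\eps N$. If $f_0$ is in the
kernel of $T_1(1+T_0)^{-1}$, the choice $f=(1+T_0)^{-1}f_0$ gives a solution of
$L_\varphi u_0=f_0$ in $B$ with $\|u_0\|_X\le C_\kappa\|f_0\|_Y$. To solve
$L_\tau u=f_1$, take $f_0=\chi_1e^{-\kappa^2x_1^2/2}f_1$ and
$u=\chi_1e^{\kappa^2x_1^2/2}u_0$.
\end{proof}

We turn to the transport equation. Let $\omega\in S_e$ and $\zeta=e+i\omega$.
An \emph{amplitude} for $A$ is a function $a\in L^\infty(\R^n)$ with
$\zeta\cdot(\nabla+iA)a=0$ in $\R^n$. Write $x=x''+se+t\omega$ with
$x''\in\{e,\omega\}^\perp$, and put
\begin{gather*}
\cR_\omega g(x'')=\int_{\R^2}g(x''+se+t\omega)\,ds\,dt,\\
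\Phi_A(x)=\frac1{2\pi i}\int_{\R^2}
\frac{\zeta\cdot A(x-se-t\omega)}{s+it}\,ds\,dt .
\end{gather*}
On almost every plane $x''=\text{const}$, the restriction of $A$ is in
$L^p(\R^2)$. On such a plane $\zeta\cdot\nabla\Phi_A=-i\zeta\cdot A$, and
$|\Phi_A|$ is bounded by a constant times the $L^p$ norm of this restriction,
by H\"older's inequality. Thus $\theta(x'')e^{\Phi_A}$ is an amplitude whenever
$\theta$ is the indicator function of a set of planes on which these norms are
bounded. An amplitude remains one after multiplication by a bounded function of
$x''$.

\begin{lem}\label{lem_quasi}
Let $a\in C_0^\infty(\R^n)$ and $u=e^{i\tau\omega\cdot x}a$. Then $L_\tau u$
agrees in $B$ with some $f\in Y$, and as $\tau\to\infty$, uniformly in
$\omega\in S_e$,
\[
\|u\|_X\le\|a\|+\|\zeta\cdot\nabla a\|+o(1),\qquad
\|f\|_Y\le2\|\zeta\cdot(\nabla+iA)a\|_{L^2(B)}+o(1).
\]
\end{lem}

\begin{proof}
The first bound follows from
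$d_\tau(\tau\omega+\eta)\le|\zeta\cdot\eta|+C|\eta|^2/\tau$. For the second,
take
$f=e^{i\tau\omega\cdot x}(-2\tau\one_B\,\zeta\cdot(\nabla+iA)a+L_{A,q}a)$.
Multiplication by $e^{i\tau\omega\cdot x}$ is uniformly bounded on $Y$, and
$\|L_{A,q}a\|_Y\to0$ by dominated convergence, since $L_{A,q}a\in H^{-1}$.
\end{proof}

Given two admissible pairs, with a common exponent $p$, we introduce the closed
subspaces of $X$
\begin{align*}
Z&=\{u:L_{A_1,q_1}(e^{\tau x_1}u)=0\text{ in }B\},\\
Z'&=\{v:L_{-A_2,q_2}(e^{-\tau x_1}v)=0\text{ in }B\}.
\end{align*}
The norms of $X$ and $Y$ do not change when $e$ is replaced by $-e$, so the
preceding results apply to both equations. For a function $H$ and a vector
field $W$, let
\[
b_{H,W}(u,v)=\int(H+e\cdot W)uv\,dx
+\frac1{2\tau}\int W\cdot(v\nabla u-u\nabla v)\,dx .
\]
If $H$ and $W$ are bounded, this form is bounded on $X\times X$ uniformly in
$\tau$. We call a $\tau$--dependent form $c$ \emph{residual} if it is uniformly
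bounded on $X\times X$ and, for all $a,a'\in C_0^\infty$, we have
$c(e^{ik\cdot x}a,e^{-il\cdot x}a')=O(\tau^{-\infty})$ uniformly in
$k,l\in\tau S_e$.

\begin{prop}\label{prop_trace}
Fix $e$. For $r=1,2,\dots$, let $H^r,W^r\in C_0^\infty(B_0)$, let $c^r$ be
residual, and put $b^r=b_{H^r,W^r}+c^r$ and $H^r_\omega=H^r+\zeta\cdot W^r$.
Assume that for every $\eps$,
\begin{equation}\label{eq_small}
\liminf_{r\to\infty}\,\liminf_{\tau\to\infty}\,
s_{\eps N}(b^r|_{Z\times Z'})=0 .
\end{equation}
Then almost every $\omega\in S_e$ has the following property. If $a$ and $a'$
are amplitudes for $A_1$ and $-A_2$, and $\cR_\omega(H^r_\omega aa')$ converges
in $L^2$ as $r\to\infty$, then the limit is zero.
\end{prop}

\begin{proof}
Suppose that the property fails at $\omega$. Multiplying $a$ by a bounded
function of $x''$, we can make the integral of the limit equal to $3$. There is
then an integer $K$ such that $|a|,|a'|\le K$ and, for all $r\ge K$,
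\begin{equation}\label{eq_nondeg}
\Re\int H^r_\omega aa'\,dx>2,\qquad \|\cR_\omega(H^r_\omega aa')\|_{L^2}<K .
\end{equation}
If the proposition is false, one $K$ serves for all $\omega$ in a set $\Gamma$
of outer measure $|\Gamma|>0$. The constants $c,C$ below may depend on $K$ and
$|\Gamma|$, but not on $r$, $\eps$, $\delta$ or $\tau$.

\emph{Step 1. Approximate solutions.} Fix $r\ge K$ and $0<\delta<1$. For
$\omega\in\Gamma$, mollify $a$ and $a'$ at a small scale and multiply them by
$\chi_1$. By dominated convergence, the new functions, still called $a,a'$,
satisfy \eqref{eq_nondeg} and
\begin{equation}\label{eq_approx}
\|a\|+\|\zeta\cdot\nabla a\|<C,\qquad
\|\zeta\cdot(\nabla+iA_1)a\|_{L^2(B)}<\delta,
\end{equation}
as well as the analogous bounds for $a'$ and $-A_2$. With $a,a'$ held fixed,
these inequalities persist in a neighborhood of $\omega$. By regularity of the
measure, there are finitely many disjoint compact sets $\Gamma_i\subset S_e$,
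of total measure at least $|\Gamma|/2$, on each of which they hold with one
pair $a,a'$.

Let $J$ be a maximal $1$--separated subset of $\tau\bigcup_i\Gamma_i$. Then
$cN\le\#J\le CN$. For $k\in J$, let $a_k,a_k'$ be the pair attached to
$k/\tau$, and define $U,U':\C^J\to X$ by
\[
U\gamma=\sum_k\gamma_ke^{ik\cdot x}a_k,\qquad
U'\gamma=\sum_k\gamma_ke^{-ik\cdot x}a'_k .
\]
Let $\cM$ be the matrix of the form $b^r(U\gamma,U'\gamma')$. In what follows
$\tau$ is large, depending on all the other parameters.

\emph{Step 2. Many singular values of $\cM$ are large.} Only finitely many
smooth functions are involved, so integration by parts gives
\[
\cM_{kl}=(H^r_{k/\tau}a_ka_l')^\wedge(l-k)
+O\big(\tau^{-1}(1+|l-k|)^{-n}\big).
\]
The implied constants in this step may depend on $r$ and $\delta$. By
\eqref{eq_nondeg}, $\Re\operatorname{tr}\cM\ge\#J$.

Fix $k=\tau\omega\in J$. The terms with $|l-k|>\tau^{1/(2n)}$ contribute $o(1)$
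to $\sum_l|\cM_{kl}|^2$. There are $O(\tau^{1/2})$ other terms. For them
$a'_l=a'_k$, and $l-k$ differs by $|l-k|^2/(2\tau)\le\tau^{-2/3}$ from its
projection $\eta_l$ onto $\{e,\omega\}^\perp$. In particular the $\eta_l$ are
$1/2$--separated. On $\{e,\omega\}^\perp$, the Fourier transform of
$H^r_\omega a_ka'_k$ is that of $g=\cR_\omega(H^r_\omega a_ka_k')$. As $g$ is
supported in a fixed ball, the Plancherel--P\'olya inequality gives
$\sum_l|\hat g(\eta_l)|^2\le C\|g\|_{L^2}^2\le CK^2$. Hence
$\sum_l|\cM_{kl}|^2\le CK^2+o(1)$ uniformly in $k$, and $|\cM|_2\le C$. By the
Cauchy--Schwarz inequality,
\[
\#J\le\sum_js_j(\cM)\le C\eps^{1/2}N+\#J\,s_{7\eps N}(\cM).
\]
We fix $\eps$, independent of $r$ and $\delta$, so that this forces
$s_{7\eps N}(\cM)\ge1/2$.

\emph{Step 3. Exact solutions.} By Lemma \ref{lem_quasi} and
\eqref{eq_approx}, we have $|U|_2\le C$ and $L_\tau U=\mathcal F$ in $B$, where
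$\mathcal F:\C^J\to Y$ and $|\mathcal F|_2\le C\delta$. Hence there is a
subspace $\mathcal V\subset\C^J$ of codimension at most $3\eps N$ on which
\[
\|U\gamma\|_X\le C\eps^{-1/2}|\gamma|,\qquad
\|\mathcal F\gamma\|_Y\le C\delta\eps^{-1/2}|\gamma|,\qquad
\mathcal F\gamma\in Y_0 .
\]
By Proposition \ref{prop_solv}, $U-\mathcal G\mathcal F$ maps $\mathcal V$ into
$Z$, and it differs from $U|_{\mathcal V}$ by at most $C_\eps\delta$ in norm.
The same construction applies to $U'$ on a subspace $\mathcal V'$. Therefore
\[
\tfrac12\le s_{7\eps N}(\cM)\le s_{\eps N}(\cM|_{\mathcal V\times\mathcal V'})
\le C_\eps\,s_{\eps N}(b^r|_{Z\times Z'})+C_{\eps,r}\,\delta .
\]
Choose $\delta$ with $C_{\eps,r}\delta\le1/4$. We get
$\liminf_\tau s_{\eps N}(b^r|_{Z\times Z'})\ge1/(4C_\eps)$ for every $r\ge K$,
which contradicts \eqref{eq_small}.
\end{proof}

\section{An averaged estimate for products of solutions}\label{sec_av}

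To verify \eqref{eq_small}, we use the Ky Fan norms
\[
[T]_\rho=\Big(\frac1N\sum_{j=0}^{N-1}s_j(T)^\rho\Big)^{1/\rho},
\qquad\rho=1,2 .
\]
They satisfy the triangle inequality, and
\[
\eps\,s_{\eps N}(T)\le[T]_1\le[T]_2\le\min(\|T\|,|T|_2,|T|_p).
\]
By Horn's inequality $\sum_{j<N}s_j(ST)\le\sum_{j<N}s_j(S)s_j(T)$, the form
$b(u,v)=\int Su\cdot Tv\,dx$ satisfies $[b]_1\le[S]_2[T]_2$. See
\cite[Chapter 1]{Simon} for these facts.

Let $\phi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. The letters $\mu,\nu,\lambda$ denote numbers in
$\{1,2,4,\dots\}$, and $\mu,\nu\le\tau$. Terms with larger $\mu$ or $\nu$ are
understood to be zero. Define Fourier multipliers $E_\mu$ and $\Pi$ by
\[
E_{\le\nu}=\sum_{\mu\le\nu}E_\mu=\phi\Big(\frac{|P_\tau(D)|}{\tau\nu}\Big),
\qquad \Pi=\sum_{\mu\le\tau}E_\mu ,
\]
and let $\one_\nu$ be the projection onto the frequencies with
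$d_\tau\le2\nu$. All the symbols are even. By \eqref{eq_symbol}, on the support
of $E_\nu$ we have $|\xi|\le2\tau$ and $d_\tau\le2\nu$, and also
$d_\tau\ge\nu/6$ if $\nu\ge2$. On the support of $1-\Pi$ we have
$d_\tau\ge\tau/8$, so that
\begin{equation}\label{eq_high}
\|\Lambda(1-\Pi)u\|\le C\|u\|_X .
\end{equation}
The set $\{d_\tau\le2\mu\}$ has measure at most $CN\mu^2$. Put
$\alpha=1-2/p>0$. For operators from $X$ to $L^2$, \eqref{eq_KSS} gives
\begin{equation}\label{eq_low}
|gE_\mu|_p\le C\mu^{-\alpha}\|g\|_p,\qquad |g\Pi|_p\le C\|g\|_p .
\end{equation}
The same bounds hold with $\tau^{-1}\nabla E_\mu$ and $\tau^{-1}\nabla\Pi$ in
place of $E_\mu$ and $\Pi$.

For $t\ge1$, let $\E$ denote the mean over $(e,\tau)\in S^{n-1}\times[t,2t]$,
and put $\av{T}_\rho=(\E[T]_\rho^\rho)^{1/\rho}$. Constants in this section do
not depend on $t$. The next lemma is a variant of the averaging estimates in
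\cite{HT,Hab15}. Compare also \cite[Lemma 2.10]{CJLT2}.

\begin{lem}\label{lem_av}
Let $T$ be an operator on $L^2$, depending on $(e,\tau)$, whose kernel on the
Fourier side is bounded in modulus by
\[
\one_{\{d_\tau(\xi+\eta)\le2\nu\}}\,h(\eta)\,\one_{\{d_\tau(\xi)\le2\mu\}}
\]
at $(\xi+\eta,\xi)$, where $h$ is independent of $(e,\tau)$. Then
\[
\E|T|_2^2\le C\mu^2\nu^2\int\frac{h(\eta)^2}{(\mu+\nu+|\eta|)^2}\,d\eta .
\]
\end{lem}

\begin{proof}
We must bound the mean measure of the set of $\xi$ for which
$d_\tau(\xi)\le2\mu$ and $d_\tau(\xi+\eta)\le2\nu$. By symmetry assume
$\mu\le\nu$. The bound $CN\mu^2$ suffices for $|\eta|\le\nu$. In general, such
a $\xi$ satisfies
\begin{equation}\label{eq_slab}
|\xi|\le6t,\qquad \big|2\xi\cdot\eta+|\eta|^2\big|\le Ct\nu,
\end{equation}
and also $||\xi|-\tau|\le2\mu$, $|e\cdot\xi|\le2\mu$, $|e\cdot\eta|\le4\nu$.
For fixed $\xi$, the condition on $\tau$ has probability at most $4\mu/t$. The
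conditions on $e$ have probability at most $C\mu\nu/(|\eta||\xi^\perp|)$, where
$\xi^\perp$ is the component of $\xi$ orthogonal to $\eta$. Indeed, the cone
over this set of $e$ lies in the intersection of the unit ball with two slabs.
Integration over the region \eqref{eq_slab} gives the bound
\[
C\,\frac\mu t\cdot\frac{\mu\nu}{|\eta|}\cdot\frac{t\nu}{|\eta|}\cdot t^{n-2}
\le\frac{CN\mu^2\nu^2}{|\eta|^2}. \qedhere
\]
\end{proof}

In particular, for a fixed $g\in H^{-1}$, the operator
$\one_\nu gE_\mu:X\to L^2$ satisfies
\begin{equation}\label{eq_av}
\E|\one_\nu gE_\mu|_2^2\le C\nu^2\|(\nu+|D|)^{-1}g\|^2 .
\end{equation}

\begin{prop}\label{prop_av}
Let $f\in L^p(\R^n,\C^n)$ be supported in $B_0$, and consider the form
$b(u,v)=\langle\dv f,(\Pi\chi u)(\Pi\chi v)\rangle$. There is a measurable
function $\Xi(e,\tau)\ge[b|_{Z\times Z'}]_1$ such that $\E\,\Xi\le C\|f\|_p$
for all $t\ge1$, with $C$ independent of $f$.
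\end{prop}

\begin{proof}
We shall write $b$, on $Z\times Z'$, as a sum of explicit forms defined on
$X\times X$, and $\Xi$ will be the sum of their norms $[\,\cdot\,]_1$. Put
$g=\dv f$, and note that $\|g\|_{H^{-1}}\le\|f\|\le C\|f\|_p$. Expand
$b=\sum_{\mu,\nu}\langle g,(E_\nu\chi u)(E_\mu\chi v)\rangle$. We treat the
terms with $\mu\le\nu$, using only the equation for $u$. The terms with
$\nu<\mu$ are treated in the same way, using the equation for $v$. Our sum is
\begin{equation}\label{eq_sum}
\sum_\nu\int(\nu E_\nu\chi u)\,S_\nu(g)\chi v\,dx,\qquad
S_\nu(g)=\nu^{-1}\one_\nu\,g\,E_{\le\nu}:X\to L^2 .
\end{equation}
Since $\chi$ is bounded on $X$, we write $v$ for $\chi v$ from now on. We have
\[
\av{\nu^{-1}\one_\nu gE_\mu}_2\le C\min\big(1,(t/\nu)\mu^{-\alpha}\big)\|f\|_p .
\]
The first bound follows from \eqref{eq_av}. The second follows from
\eqref{eq_low}, because $g=\sum_j[\p_j,f_j]$ as an operator. Summing in
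$\mu\le\nu$, we get
\begin{equation}\label{eq_S}
\av{S_\nu(g)}_2\le C\min\big(\log(2\nu),\log(4t/\nu)\big)\|f\|_p .
\end{equation}

\emph{Step 1. Use of the equation.} Write $A,q$ for $A_1,q_1$, and
$D_\tau=D-i\tau e$. For $\nu\ge2$ let $M_\nu=\tau\nu E_\nu P_\tau^{-1}$. Its
symbol is a fixed $C_0^\infty$ function of $P_\tau(\xi)/(\tau\nu)$, so
\begin{equation}\label{eq_M}
|\p_\xi^\gamma M_\nu(\xi)|\le C_\gamma\nu^{-|\gamma|}.
\end{equation}
We claim that for $u\in Z$,
\begin{equation}\label{eq_expand}
\nu E_\nu\chi u=\mathcal E_\nu u
-\tau^{-1}M_\nu(A\cdot D_\tau+D_\tau\cdot A)E_{\le\nu/32}\,u,
\end{equation}
where $\mathcal E_\nu:X\to L^2$ and
$\av{\mathcal E_\nu}_2\le C(\nu^{-\alpha}+(\nu/t)^{1/2})$. For $\nu<32$ the
last term is omitted and the claim is trivial. For $\nu\ge32$, we start from
\[
\nu E_\nu\chi u=\tau^{-1}M_\nu\big([P_\tau,\chi]u-\cA_\tau u\big)
\]
and place four contributions in $\mathcal E_\nu$.

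(i) We have $[P_\tau,\chi]u=-2(\nabla+\tau e)\cdot(u\nabla\chi)+u\Delta\chi$.
As $d_\tau\ge\nu/6$ on the support of $M_\nu$, this contributes an operator of
norm $O(\nu^{-1})$.

(ii) By \eqref{eq_high}, $\cA_\tau(1-\Pi)$ is a finite sum of operators
$\cD w'T$, where $\cD$ is $1$ or $\tau^{-1}\p_j$, $|w'|\le w$, and
$T:X\to L^2$ is uniformly bounded. On $L^2$ we have $|M_\nu\cD w'|_2\le C\nu$
by \eqref{eq_KSS}. The contribution is $O(\nu/t)$.

(iii) Since $A^2+q\in H^{-1}$, the bounds \eqref{eq_pert}, \eqref{eq_low} and
\eqref{eq_av} give
$\av{\tau^{-1}M_\nu(A^2+q)E_\mu}_2\le C\min(\mu^{-\alpha},\nu/t)$. The sum in
$\mu$ is $O((\nu/t)^{1/2})$.

(iv) By \eqref{eq_pert} and \eqref{eq_low}, the terms
$(A\cdot D_\tau+D_\tau\cdot A)E_\mu$ with $\mu>\nu/32$ contribute
$O(\nu^{-\alpha})$.

This proves the claim. By \eqref{eq_S}, the terms $\mathcal E_\nu u$ contribute
to \eqref{eq_sum} a form with $\av{\,\cdot\,}_1\le C\|f\|_p$.

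The last term in \eqref{eq_expand} is a sum of $2n$ terms. A component of
$\tau^{-1}D_\tau$ on the left can be absorbed into $M_\nu$, preserving its
support and \eqref{eq_M}. One on the right, restricted to $|\xi|\le2\tau$, is
bounded on $X$. We may therefore regard $A$ as a scalar function and consider
$M_\nu AE_{\le\nu/32}$. Put $A_{\le\lambda}=\phi(|D|/\lambda)A$,
$A_\lambda=A_{\le\lambda}-A_{\le\lambda/2}$ and
$A_{>\lambda}=A-A_{\le\lambda}$, and similarly for $g$. The part
$A_{\le\nu/32}$ does not contribute, since it produces frequencies with
$d_\tau\le\nu/8$. It remains to estimate
\begin{equation}\label{eq_main}
\sum_{\nu\ge32}\ \sum_{\lambda\ge\nu/16}\int T_{\nu,\lambda}u\,
\big(S_\nu(g_{\le8\lambda})+S_\nu(g_{>8\lambda})\big)v\,dx,
\end{equation}
where $T_{\nu,\lambda}=M_\nu A_\lambda E_{\le\nu/32}$.

\emph{Step 2. The terms with $g_{\le8\lambda}$.} Fix $j\ge-4$ and let
$\lambda=2^j\nu$. The sum over $\nu$ is the pairing of $\mathcal T_ju$ with
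$\mathcal S_jv$, where
\[
\mathcal T_j=(T_{\nu,2^j\nu})_\nu,\qquad
\mathcal S_j=\big(S_\nu(g_{\le2^{j+3}\nu})\big)_\nu
\]
map $X$ to $\ell^2(L^2)$. Let $\mathcal T_{j,\mu}$ and $\mathcal S_{j,\mu}$ be
the parts coming from the summand $E_\mu$ of $E_{\le\nu/32}$ and $E_{\le\nu}$.
The Littlewood--Paley inequality gives
\[
\Big\|\Big(\sum_\lambda|A_\lambda|^2\Big)^{1/2}\Big\|_p\le C,\qquad
\Big\|\Big(\sum_\lambda|\lambda^{-1}g_{\le\lambda}|^2\Big)^{1/2}\Big\|_p
\le C\|f\|_p .
\]
For the second bound, note that
$\lambda^{-1}g_{\le\lambda}=\Psi(D/\lambda)\cdot f$, where
$\Psi(\eta)=i\eta\phi(|\eta|)$ is in $C_0^\infty$ and vanishes at $0$. Applying
\eqref{eq_low} to these square functions, we get
\[
|\mathcal T_{j,\mu}|_p\le C\mu^{-\alpha},\qquad
|\mathcal S_{j,\mu}|_p\le C2^j\mu^{-\alpha}\|f\|_p .
\]
On the other hand, by \eqref{eq_av} and Plancherel's theorem,
\begin{align*}
\E|\mathcal T_{j,\mu}|_2^2&\le C2^{-2j}\sum_\nu\|A_{2^j\nu}\|^2\le C2^{-2j},\\
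\E|\mathcal S_{j,\mu}|_2^2&\le C\int|\hat f(\eta)|^2
\sum_{\nu\ge2^{-j-4}|\eta|}\frac{|\eta|^2}{(\nu+|\eta|)^2}\,d\eta
\le C(j+5)\|f\|_p^2 .
\end{align*}
Taking the better bound for each $\mu$ and summing, we obtain
\[
\av{\mathcal T_j}_2\le C(j+5)2^{-j},\qquad
\av{\mathcal S_j}_2\le C(j+5)^{3/2}\|f\|_p .
\]
The products are summable in $j$, as required.

\emph{Step 3. The terms with $g_{>8\lambda}$.} Let $I_{\nu,\lambda}(A)$ be the
form $\int T_{\nu,\lambda}u\,S_\nu(g_{>8\lambda})v\,dx$. It is linear in $A$.
We claim that, with constants independent of $A\in L^2$,
\begin{align}
\av{I_{\nu,\lambda}(A)}_1&\le C(\log\nu)^2\,(\nu/\lambda)\,\|A\|\,\|f\|,
\label{eq_I1}\\
\av{I_{\nu,\lambda}(A)}_1&\le
C(\log\nu)^2\,\nu^{-1}(\lambda/\nu)^n\,\|A\|_\infty\|f\| .\label{eq_I2}
\end{align}
The first bound follows by applying \eqref{eq_av} to each of the two factors.
For the second, write
\[
I_{\nu,\lambda}(A)(u,v)=\nu^{-1}\sum_{\mu\le\nu}\ \sum_{\mu'\le\nu/32}
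\langle E_\mu\,g_{>8\lambda}M_\nu A_\lambda\,E_{\mu'}u,v\rangle .
\]
By \eqref{eq_M}, for each $\xi$, $e$ and $\tau$ we have
\[
M_\nu(\xi+\eta')\phi(|\eta'|/(2\lambda))=\int e^{iy\cdot\eta'}k(y)\,dy,\qquad
|k(y)|\le k_*(y):=\frac{C\lambda^n}{(1+\nu|y|)^{n+1}} .
\]
The cutoff equals $1$ on the support of $\widehat{A_\lambda}$. Hence the
Fourier kernel of $g_{>8\lambda}M_\nu A_\lambda$ at $(\xi+\eta,\xi)$ is bounded
by
\[
h(\eta)=\int k_*(y)\,
\big|\big(g_{>8\lambda}\,A_\lambda(\cdot+y)\big)^\wedge(\eta)\big|\,dy,
\]
which is independent of $\xi$, $e$ and $\tau$. For $\lambda'\ge16\lambda$, the
product $g_{\lambda'}A_\lambda(\cdot+y)$ has frequencies in
$\lambda'/4\le|\eta|\le4\lambda'$. By almost orthogonality,
\[
\|g_{>8\lambda}A_\lambda(\cdot+y)\|_{H^{-1}}\le C\|A\|_\infty\|f\| .
\]
Minkowski's inequality now gives
$\|(1+|\eta|)^{-1}h\|\le C(\lambda/\nu)^n\|A\|_\infty\|f\|$. Apply Lemma
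\ref{lem_av} to each pair $\mu,\mu'$. The factor $\mu\mu'$ which it produces is
cancelled on passing from $L^2\times L^2$ to $X\times X$. This proves
\eqref{eq_I2}.

Let $\sigma=1/(2n)$. By \eqref{eq_I1}, the sum over $\lambda>\nu^{1+\sigma}$ is
at most $C(\log\nu)^2\nu^{-\sigma}\|f\|$. For the $O(\log\nu)$ remaining values
of $\lambda$, split $A=A'+A''$ with $A'=A\one_{\{|A|\le\nu^{1/4}\}}$. Then
$\|A''\|\le C\nu^{-(p-2)/8}$. Using \eqref{eq_I2} for $A'$ and \eqref{eq_I1}
for $A''$, we get
\[
\av{I_{\nu,\lambda}(A)}_1\le
C(\log\nu)^2\big(\nu^{-1/4}+\nu^{-(p-2)/8}\big)\|f\| .
\]
The resulting bounds are summable over dyadic $\nu$. This completes the
estimate of \eqref{eq_main}.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

We start with gauge transformations. Some care is needed, as a complex gauge
factor may be unbounded.

\begin{lem}\label{lem_gauge}
Let $(A,q)$ be admissible. Let $\psi\in H^1(\R^n)$ vanish outside $B_0$, with
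$\beta(|\nabla\psi|)<\infty$ and $\beta(|\nabla\Im\psi|)=0$. If
$u\in H^1(\R^n)$ and $L_{A,q}u=0$ in $B$, then $e^{-i\psi}u\in H^1(\R^n)$ and
$L_{A+\nabla\psi,q}(e^{-i\psi}u)=0$ in $B$.
\end{lem}

\begin{proof}
Let $\psi_k$ be the truncation of $\Im\psi$ to $[-k,k]$. Multiplication by
$e^{\psi_k}$, and by $e^{-i\Re\psi}$, preserves $H^1$. The function
$y_k=\chi e^{\psi_k}u$ satisfies
$L_{A+i\nabla\psi_k,q}\,y_k=[-\Delta,\chi]u$. By Lemma \ref{lem_garding},
\[
\|y_k\|_{H^1}\le C\|y_k\|+C,
\]
uniformly in $k$. The same holds for $y_k=\chi e^{\psi_k}$, since then
$\nabla y_k=y_k\nabla\psi_k+\nabla\chi$. In both cases the inequalities of
H\"older and Sobolev give, for $s>0$,
\[
\|y_k\|\le Ce^s+C|\{\Im\psi>s\}|^{1/n}\|y_k\|_{H^1}.
\]
Taking $s$ large, we see that $y_k$ is bounded in $H^1$. Hence
$e^{-i\psi}u\in H^1$, and $e^{-i\psi}v\in H^1_0(B)$ for $v\in C_0^\infty(B)$.
The product and chain rules hold almost everywhere, by absolute continuity on
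lines. They give
$\cB_{A+\nabla\psi,q}(e^{-i\psi}u,v)=\cB_{A,q}(u,e^{-i\psi}v)=0$.
\end{proof}

From now on $C_{A_1,q_1}=C_{A_2,q_2}$. This assumption is used only through the
usual integral identity, compare \cite{Sun,KU}.

\begin{prop}\label{prop_identity}
Let $u,v\in H^1(\R^n)$ satisfy $L_{A_1,q_1}u=0$ and $L_{-A_2,q_2}v=0$ in
$\Omega$. Then $(\cB_{A_1,q_1}-\cB_{A_2,q_2})(u,v)=0$.
\end{prop}

\begin{proof}
There is $\tilde u\in\mathcal H$ with $\tilde u-u\in H^1_0(\Omega)$ and
$\cB^\Omega_{A_1,q_1}(u,v)=\cB^\Omega_{A_2,q_2}(\tilde u,v)$. Moreover,
$\cB^\Omega_{A_2,q_2}(\tilde u-u,v)=\cB^\Omega_{-A_2,q_2}(v,\tilde u-u)=0$.
Outside $\Omega$ the two integrands agree.
\end{proof}

Let us first recover the magnetic field. Put
\[
W=A_1-A_2,\qquad V_0=A_1^2-A_2^2+V_1-V_2,\qquad F_0=F_1-F_2 .
\]
A superscript $r$ will denote convolution with a standard nonnegative mollifier
at scale $c/r$, with $c$ so small that the supports stay in $B_0$. Applying
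Proposition \ref{prop_identity} to $e^{\tau x_1}u$ and $e^{-\tau x_1}v$, we get
$2i\tau\,b_{0,W}(u,v)=\langle V_0+\dv F_0,uv\rangle$ on $Z\times Z'$. Thus, on
this space,
\begin{equation}\label{eq_magn}
\begin{aligned}
b_{0,W^r}(u,v)={}&b_{0,W^r-W}(u,v)
-\frac1{2i\tau}\int(F_0-F_0^r)\cdot\nabla(uv)\,dx\\
&+\frac1{2i\tau}\int(V_0+\dv F_0^r)uv\,dx .
\end{aligned}
\end{equation}
Let $g\in L^p$ with $\beta(g)<\infty$, and let $\cD$ be $1$ or $\tau^{-1}\p_j$.
Split the integrand of the form $\int gu\,\cD v\,dx$ as
\[
(g\Pi u)\,\cD v+((1-\Pi)u)\,g\cD\Pi v+(g(1-\Pi)u)\,\cD(1-\Pi)v .
\]
By \eqref{eq_low} and \eqref{eq_high}, this form has
$[\,\cdot\,]_1\le C\|g\|_p+C_g/\tau$ on $X\times X$. This applies to the first
two terms on the right of \eqref{eq_magn}. The same estimates give
$[g]_2\le C_g$ for $g:X\to L^2$. Taking $g=|V_0+\dv F_0^r|^{1/2}$, we see that
the last term has $[\,\cdot\,]_1\le C_r/\tau$. Hence, for every $e$,
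\[
\limsup_{\tau\to\infty}\,[b_{0,W^r}|_{Z\times Z'}]_1
\le C(\|W-W^r\|_p+\|F_0-F_0^r\|_p)\to0,\qquad r\to\infty .
\]

We may therefore apply Proposition \ref{prop_trace} with
$a=\theta e^{\Phi_{A_1}}$ and $a'=\theta e^{-\Phi_{A_2}}$. Here $\theta$ is the
indicator function of the set of planes on which the $L^p$ norms of $A_1$ and
$A_2$ are at most $m$. Letting $m\to\infty$, we obtain
$\cR_\omega(e^{\Phi_W}\zeta\cdot W)=0$ for almost every $\omega\in S_e$.

The exponential is removed by the argument of Eskin and Ralston \cite{ER}, see
also \cite{Sun,KU}. On almost every plane, $\Phi_W$ is bounded, belongs to
$H^1_{\rm loc}(\R^2)$, and is holomorphic and $O(|s+it|^{-1})$ near infinity.
On such a plane
\[
(e^{\Phi_W}-1)\,\zeta\cdot W=i\zeta\cdot\nabla(e^{\Phi_W}-1-\Phi_W).
\]
The right hand side has integral zero by the divergence theorem, since the
function being differentiated is $O(|s+it|^{-2})$. Thus
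$\cR_\omega(\zeta\cdot W)=0$, that is,
\[
(e+i\omega)\cdot\widehat W(\xi)=0,\qquad \xi\in\{e,\omega\}^\perp .
\]
By continuity this holds for all $\omega\in S_e$. Using both $\omega$ and
$-\omega$, and recalling that $n\ge3$, we get $e\cdot\widehat W(\xi)=0$ whenever
$e\perp\xi$. Hence $\widehat W(\xi)$ is parallel to $\xi$, and $dA_1=dA_2$ in
$\R^n$.

It remains to show that $Q:=q_1-q_2$ vanishes. By the Poincar\'e lemma,
$W=\nabla\psi$ with $\psi\in H^1(\R^n)$ vanishing outside $B_0$. The pair
$(A_2,q_1)$ is admissible, and Lemma \ref{lem_gauge} applies to it and to
$\psi$. Let $u,v\in H^1(\R^n)$ satisfy $L_{A_2,q_1}u=0$ and $L_{-A_2,q_2}v=0$
in $B$. Testing these equations with $\chi v$ and $\chi u$ and subtracting, we
get
\[
\langle Q,uv\rangle=-\int\nabla\chi\cdot(v\nabla u-u\nabla v)\,dx .
\]
The right hand side is unchanged if $u$ is replaced by $u_1=e^{-i\psi}u$, which
solves $L_{A_1,q_1}u_1=0$ in $B$. By the same computation it then equals
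$(\cB_{A_1,q_1}-\cB_{A_2,q_2})(u_1,v)$, which is zero by Proposition
\ref{prop_identity}. We now let $Z,Z'$ be the spaces associated with the pairs
$(A_2,q_1)$ and $(A_2,q_2)$. We have shown that
\begin{equation}\label{eq_Q}
\langle Q,uv\rangle=0,\qquad u\in Z,\quad v\in Z' .
\end{equation}

Write $Q-Q^r=\tilde V_r+\dv\tilde F_r$, where
$\tilde V_r=(V_1-V_2)-(V_1-V_2)^r$ and $\tilde F_r=F_0-F_0^r$. Put
$w_r=|\tilde F_r|+|\tilde V_r|^{1/2}$. Then $\|w_r\|_p\to0$. The maps
$w_r:H^1\to L^2$ are uniformly bounded, by Jensen's inequality and the
translation invariance of $H^1$. The form
\[
c^r(u,v)=\langle Q-Q^r,((1-\Pi)\chi u)((1-\Pi)\chi v)\rangle
\]
is residual, by \eqref{eq_high} and the rapid decay of $\widehat{\chi a}$ for
$a\in C_0^\infty$. By \eqref{eq_Q}, on $Z\times Z'$ we have
\begin{align*}
-(b_{Q^r,0}+c^r)(u,v)={}&
\big\langle Q-Q^r,(\Pi\chi u)((1-\Pi)\chi v)\big\rangle\\
&+\big\langle Q-Q^r,((1-\Pi)\chi u)(\Pi\chi v)\big\rangle\\
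&+\big\langle\tilde V_r+\dv\tilde F_r,(\Pi\chi u)(\Pi\chi v)\big\rangle .
\end{align*}
The first two forms have $[\,\cdot\,]_1\le C\|w_r\|_p$. This follows from the
second bound in \eqref{eq_pert}, applied to $Q-Q^r$ and $w_r$, together with
\eqref{eq_low} and \eqref{eq_high}. The form with $\tilde V_r$ has
$[\,\cdot\,]_1\le C\|w_r\|_p^2$ by \eqref{eq_low}. For the form with
$\dv\tilde F_r$, Proposition \ref{prop_av} supplies a majorant $\Xi_r$, and
Fatou's lemma gives
\[
\int_{S^{n-1}}\liminf_{r\to\infty}\,\liminf_{\tau\to\infty}\,
\Xi_r(e,\tau)\,de\le C\liminf_{r\to\infty}\|\tilde F_r\|_p=0 .
\]
Thus \eqref{eq_small} holds for almost every $e$, with $H^r=Q^r$ and $W^r=0$.

Finally, $Q\in H^{-1}$ has compact support and $n\ge3$. By rotation invariance,
\begin{equation}\label{eq_planch}
\int_{S^{n-1}}\int_{S_e}\|\widehat Q\|^2_{L^2(\{e,\omega\}^\perp)}\,d\omega\,de
=c_n\int_{\R^n}\frac{|\widehat Q(\xi)|^2}{|\xi|^2}\,d\xi<\infty ,
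\end{equation}
with $c_n>0$. So for almost every $(e,\omega)$, the functions $\cR_\omega Q^r$
converge in $L^2$ to the function whose Fourier transform is the restriction of
$\widehat Q$ to $\{e,\omega\}^\perp$. Apply Proposition \ref{prop_trace} with
$a=\theta e^{\Phi_{A_2}}$ and $a'=\theta e^{-\Phi_{A_2}}$, so that
$aa'=\theta$, and let $m\to\infty$ as before. The limit vanishes for almost
every $(e,\omega)$, and \eqref{eq_planch} gives $Q=0$. This proves Theorem
\ref{thm_main}, and with it Theorem \ref{thm_crit}. \qed

\end{document}
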